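\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{Differentiability of optimal flows:\\ from congested traffic to the transport density}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the optimal flow $\sigma_0$ in Beckmann's problem with cost $|\sigma|+\frac{\lambda}{p}|\sigma|^p$. For $\lambda=1$ it is the flux in the widely degenerate or singular equation
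\[
-\dv\Big((|\nabla u|-1)_+^{q-1}\frac{\nabla u}{|\nabla u|}\Big)=f,\qquad q=p',
\]
and for $\lambda=0$ its modulus is the transport density of Monge's problem. In convex planar domains we prove that $f\in BV$ implies $|\sigma_0|\sigma_0\in BV$, with a bound independent of $\lambda$. Thus the transport density has half a derivative in $L^2$, which is optimal. We also prove that its square depends on the datum in a Lipschitz way, and we find its sharp regularity for Besov data. We then turn to the Sobolev regularity of the flux of local solutions in the singular range $1<q<2$. In the plane and for smooth data, it holds if $q>3/2$ and fails if $q<3/2$.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded Lipschitz domain and let $f$ be a function on $\Omega$ with zero mean. This paper concerns Beckmann's problem \cite{Be}
\begin{equation}
\min\Big\{\int_\Omega\HH(\sigma)\,dx:\ -\dv\sigma=f\text{ in }\Omega,\ \langle\sigma,\nu\rangle=0\text{ on }\partial\Omega\Big\}\tag{P1}\label{P1}
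\end{equation}
and its dual
\begin{equation}
\max\Big\{\int_\Omega uf\,dx-\int_\Omega\HH^*(\nabla u)\,dx\Big\},\tag{P2}\label{P2}
\end{equation}
for the cost
\[
\HH(\sigma)=|\sigma|+\frac{\lambda}{p}|\sigma|^p,\qquad 1<p<\infty,\quad\lambda\ge0 .
\]
We write $q=p/(p-1)$ and denote the minimizer of \eqref{P1} by $\sigma_0$.

The parameter $\lambda$ measures congestion. Every positive value reduces by scaling to $\lambda=1$. In that case $\sigma_0=\nabla\HH^*(\nabla u)$, where $u$ solves \eqref{P2} and hence the equation
\begin{equation}
-\dv\Big((|\nabla u|-1)_+^{q-1}\frac{\nabla u}{|\nabla u|}\Big)=f .\label{eq}
\end{equation}
If $\lambda=0$ and $\Omega$ is convex, \eqref{P2} is the Kantorovich dual of Monge's problem between $f_+$ and $f_-$, and $|\sigma_0|$ is the \emph{transport density}. The potential $u$ is in general only Lipschitz, so the natural regularity question is how many derivatives the flow $\sigma_0$ has.

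For $\lambda=1$, $q\ge2$ and $f\in W^{1,p}$, Brasco, Carlier and Santambrogio \cite{BCS} proved that $\sigma_0$ belongs to a Sobolev space $W^{1,r}_{loc}$. They used this to construct traffic equilibria through the DiPerna--Lions theory. For $1<q<2$, Ambrosio \cite{Am} obtained $\sigma_0\in B^{s}_{p,\infty,loc}$ with $s=\frac{2}{p(3-q)}$, and left Sobolev regularity open. Later second-order estimates control a function vanishing like a high power of $|\sigma_0|$ \cite{AGP}, or the derivative of $|\nabla u|$ along the flow \cite{ISV}. The continuity of $\sigma_0$ is studied in \cite{SV,CF,BDGP}. These results rest on the strict convexity of $\HH$, and give no regularity of $|\sigma_0|$ in the limit $\lambda\to0$.

Much less is known for $\lambda=0$. The transport density is unique and inherits the summability of $f$ (see \cite{FM,DP} and \cite[Chapter 4]{Sa}), and it has some regularity along each transport ray \cite{EG,BS}. In the plane it is continuous if $f_+$ and $f_-$ are continuous and positive on disjoint convex sets \cite{FGP}. For planar transport to the boundary, where the rays are given in advance, $BV$ estimates are proved in \cite{Dw2}. On the negative side, see \cite{Dw1} and Remark \ref{rem:Dw}. To our knowledge, no differentiability of any positive order was known across the rays for general data, even of class $C^\infty$.

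Our main result provides it in the plane. We extend $f$ and $\sigma_0$ by zero outside $\Omega$, and set
\[
V(f):=|Df|(\R^2).
\]

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^2$ be bounded, open and convex, let $1<p<\infty$ and $\lambda\ge0$, and let $f\in BV(\Omega)$ have zero mean. Then $|\sigma_0|\sigma_0\in BV(\Omega,\R^2)$ and
\begin{equation}
\big|D(|\sigma_0|^2)\big|(\Omega)\le 6\,\diam(\Omega)\,V(f)^2 .\label{main1}
\end{equation}
Furthermore $\sigma_0\in B^{1/2}_{2,\infty}(\R^2)$, and there is a constant $C$ depending only on $\Omega$ such that
\begin{equation}
\big\||\sigma_0|\sigma_0\big\|_{BV(\Omega)}+\sup_{h\ne0}\frac1{|h|}\int_{\R^2}|\sigma_0(x+h)-\sigma_0(x)|^2dx\le C\sqrt p\;V(f)^2 .\label{main2}
\end{equation}
\end{thm}

In particular, \emph{the square of the planar transport density has bounded variation whenever the datum does}. Almost all superlevel sets of the density therefore have finite perimeter. For the congested problem, the theorem gives an order of differentiability that is valid up to the boundary and does not deteriorate as $q\to1$.

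The same method shows how the traffic intensity responds to a change of the datum.

\begin{thm}\label{thm:stab}
Let $\Omega$, $p$ and $\lambda$ be as in Theorem \ref{thm:main}, and assume that $\lambda=0$ or that $\Omega$ is a rectangle. Let $\sigma_0,\sigma_1$ be the minimizers of \eqref{P1} for two data $f_0,f_1\in BV(\Omega)$ with zero mean. Then, for an absolute constant $C$,
\[
\int_\Omega\big||\sigma_1|^2-|\sigma_0|^2\big|\,dx\le C\diam(\Omega)\,\big(V(f_0)+V(f_1)\big)\,\|f_1-f_0\|_{L^1(\Omega)} .
\]
\end{thm}

Combining the two theorems, we can treat Besov data.

\begin{cor}\label{cor:besov}
Let $\frac12<\alpha<1$, and let $f\in B^\alpha_{1,\infty}(\R^2)$ have compact support and zero mean. Then the transport density $m$ of $f$ satisfies
\[
m^2\in B^{2\alpha-1}_{1,\infty}(\R^2)\qquad\text{and}\qquad m\in B^{\alpha-1/2}_{2,\infty}(\R^2).
\]
\end{cor}

\begin{rem}
For the transport density, the orders $\frac12$ and $\alpha-\frac12$ and the condition $\alpha>\frac12$ are optimal, and the square in Theorem \ref{thm:main} cannot be removed. See Proposition \ref{prop:sharp}.
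\end{rem}

Let us describe the idea of the proof. Difference quotients use the invariance of the problem under translations. They control the derivative of $|\sigma_0|$ only with a weight proportional to $\lambda$. We use the invariance under rotations as well. After regularization, the fields
\[
j_1=\partial_1\sigma,\qquad j_2=\partial_2\sigma,\qquad j_3=-x_2j_1+x_1j_2-\sigma^\perp
\]
are the fluxes of three solutions of the linearized equation, and their divergences are bounded in $L^1$ in terms of $V(f)$. In the plane, the determinant of any two such fluxes is bounded in $L^1$, \emph{whatever the ellipticity constants are}. Since
\[
\tfrac12\,\partial_i|\sigma|^2=x_i\det(j_1,j_2)-\det(j_i,j_3),\qquad i=1,2,
\]
this gives \eqref{main1}. The bound on the determinants is a form of Serre's compensated integrability \cite{Se}, applied in the plane where the two solutions take their values.

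Our second group of results concerns the question left open in \cite{Am}. Here the statements are local and $\lambda=1$.

\begin{thm}\label{thm:loc}
Let $n\ge2$, $1<q<2$ and $f\in C^\infty(\Omega)$. Let $u\in W^{1,q}_{loc}(\Omega)$ be a local weak solution of \eqref{eq}, and set
\[
\sigma:=\nabla\HH^*(\nabla u),\qquad \gamma:=\frac{n-1}{2n-3}-\frac1{2(q-1)} .
\]
$(a)$ If $\gamma>0$, that is $q>2-\frac1{2(n-1)}$, then $\sigma\in W^{1,r}_{loc}(\Omega)$ for some $r=r(n,q)>1$.

\noindent $(b)$ If $\gamma\le0$, then $\sigma\in B^s_{1,\infty,loc}(\Omega)$ for every $0<s<1/(1-\gamma)$.

\noindent In particular, for $n=2$ the flux is a Sobolev field if $q>\frac32$, and it lies in $B^s_{1,\infty,loc}$ for every $0<s<2(q-1)$ if $q\le\frac32$.
\end{thm}

In the plane, both the threshold and the exponent are sharp.

\begin{thm}\label{thm:cex}
Let $n\ge2$ and $1<q<\frac32$. There is a local weak solution of \eqref{eq} with $f=0$ whose flux $\sigma$ does not belong to $B^s_{1,\infty,loc}$ for any $s\in(2(q-1),1)$. In particular $\sigma\notin BV_{loc}$. If $q<\frac54$, then also $|\sigma|^2\notin BV_{loc}$.
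\end{thm}

The last assertion shows that Theorem \ref{thm:main} is of a global nature. The proof of Theorem \ref{thm:loc} uses weighted identities of the kind known for $p$-harmonic functions \cite{DPZZ}. It also uses a bound on the measure of the set where the flux is small, in the spirit of \cite{DS,ISV}. We carry out both on cubes adapted to the zero set of $f$.

Some questions remain open. We do not know whether a power of the transport density between $1$ and $2$ has bounded variation, or whether Theorem \ref{thm:main} has an analogue for $n\ge3$. Theorems \ref{thm:loc} and \ref{thm:cex} do not decide Sobolev regularity for $\frac32\le q\le2-\frac1{2(n-1)}$, which in the plane is the single value $q=\frac32$.

Section \ref{sec:prel} contains the preliminaries, including the estimate for determinants. Theorems \ref{thm:main} and \ref{thm:stab} and Corollary \ref{cor:besov} are proved in Section \ref{sec:plane}, and Theorem \ref{thm:loc} in Section \ref{sec:sing}. The examples are in Section \ref{sec:cex}.

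\section{Notations and preliminaries}\label{sec:prel}

The letters $c$ and $C$ denote positive constants that may change from line to line. For $\xi,\eta\in\R^2$ we write $\xi^\perp=(-\xi_2,\xi_1)$ and $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$, so that $\xi\wedge\eta^\perp=\langle\xi,\eta\rangle$. We set $\Delta_hv=v(\cdot+h)-v$. For $0<s<1$, a function $v\in L^r(\R^n)$ belongs to $B^s_{r,\infty}(\R^n)$ if $\|\Delta_hv\|_{L^r}\le C|h|^s$ for all $h$. The local spaces are defined by means of cut-off functions. Finally, $\varrho_k$ is a standard mollifier supported in the ball of radius $2^{-k}$.

\subsection{Optimal flows and their regularization}

The constraint in \eqref{P1} means that the zero extensions satisfy $-\dv\sigma=f$ in $\mathcal D'(\R^n)$. Let $\Omega\subset\R^2$ be bounded and convex. If $\lambda>0$ and $f\in BV(\Omega)\subset L^2(\Omega)\subset W^{1,q}(\Omega)'$, problem \eqref{P1} has a unique minimizer in $L^p$. For $\lambda=0$ we use the following known result (\cite{FM}, \cite[Sections 4.2--4.3]{Sa}). If $f\in L^1(\Omega)$, then \eqref{P1} has a unique minimizer among vector measures on $\overline\Omega$. This minimizer belongs to $L^1$ and is supported in the convex hull of the support of $f$. In particular it does not change when $\Omega$ is enlarged.

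For $0<\eps\le1$ we define
\[
\HH_\eps(\sigma)=(\eps^2+|\sigma|^2)^{1/2}+\frac{\lambda+\eps}{p}(\eps^2+|\sigma|^2)^{p/2}\ \ge\ \HH(\sigma).
\]
Then $\nabla\HH_\eps(\sigma)=g(|\sigma|)\sigma/|\sigma|$, where
\[
g(m)=m(\eps^2+m^2)^{-1/2}+(\lambda+\eps)\,m(\eps^2+m^2)^{(p-2)/2}
\]
is an odd diffeomorphism of $\R$. We denote its inverse by $G$. Direct computation gives
\begin{equation}
0<e(m):=\frac{m\,g'(m)}{g(m)}\le p\qquad\text{for }m>0.\label{elast}
\end{equation}
The conjugate $\HH_\eps^*$ is smooth, and $\nabla\HH^*_\eps(\xi)=G(|\xi|)\xi/|\xi|$. Its Hessian has the eigenvalue $G'(|\xi|)$ in the direction of $\xi$, and $G(|\xi|)/|\xi|$ in the orthogonal directions. For fixed $\eps$, both are comparable to $(1+|\xi|)^{q-2}$. The classical theory (\cite{Li} and Schauder estimates) therefore applies to
\begin{equation}
-\dv\sigma=f,\qquad\sigma=\nabla\HH_\eps^*(\nabla u).\label{reg}
\end{equation}
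For smooth $f$, weak solutions are smooth in the interior, and the solution of the Neumann problem in a smooth domain is smooth up to the boundary. The same holds in a rectangle if $f$ has compact support, since even reflection turns the problem into a periodic one. By convexity, the flux of the Neumann solution minimizes $\int\HH_\eps$ under the constraint in \eqref{P1}.

\begin{lem}\label{lem:conv}
Let $\Omega\subset\R^2$ be bounded and convex, and let $\sigma_0$ be the minimizer of \eqref{P1}. Let $\Omega_k\supset\Omega$ be convex sets converging to $\Omega$ in the Hausdorff distance. Let $\sigma_k\in L^1$ vanish outside $\Omega_k$ and satisfy
\begin{equation}
-\dv\sigma_k=f*\varrho_k\ \text{ in }\R^2,\qquad\limsup_{k\to\infty}\int\HH(\sigma_k)\,dx\le\int\HH(\sigma_0)\,dx .\label{minseq}
\end{equation}
If $|\sigma_k|^2$ converges in $L^1(\Omega)$ along a subsequence, then $\sigma_k\to\sigma_0$ in $L^2(\Omega)$ along that subsequence.
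\end{lem}

\begin{proof}
The sequence is bounded in $L^1$, and in $L^p$ if $\lambda>0$. Each of its weak limits in the sense of measures is admissible and optimal, so it equals $\sigma_0$. Along the subsequence, $|\sigma_k|$ converges in $L^2(\Omega)$ to some $\bar m\ge|\sigma_0|$. Fatou's lemma gives $\int_\Omega(\bar m+\frac\lambda p\bar m^p)\le\int_\Omega\HH(\sigma_0)$, whence $\bar m=|\sigma_0|$. Thus $\sigma_k\to\sigma_0$ weakly in $L^2(\Omega)$, with convergence of the norms.
\end{proof}

We shall produce such sequences as follows. Choose $\Omega_k$ smooth or rectangular, containing the closed $2^{-k}$-neighbourhood of $\Omega$. Let $\sigma_k$ be the flux of the Neumann problem for \eqref{reg} in $\Omega_k$, with datum $f*\varrho_k$ and $\eps=\eps_k$. The bounded field $\sigma_0*\varrho_k$ is a competitor, and $\int\HH(\sigma_0*\varrho_k)\le\int\HH(\sigma_0)$ by Jensen's inequality. So \eqref{minseq} holds if $\eps_k\to0$ fast enough. We call the $\sigma_k$ \emph{regularized flows}. Note that $V(f*\varrho_k)\le V(f)$.

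\subsection{An estimate for determinants}

We use the following consequence of the theorems of Brenier \cite{Br} and Caffarelli \cite{Ca}. If $B\subset\R^2$ is an open disc and $h\in C^\infty(\overline B)$ is positive, there is a convex $\psi\in C^\infty(B)$ with
\begin{equation}
\det D^2\psi=h^2,\qquad|\nabla\psi|\le\pi^{-1/2}\|h\|_{L^2(B)}\qquad\text{in }B.\label{MA}
\end{equation}
Indeed, $\nabla\psi$ is the optimal map from $h^2dz$ to Lebesgue measure on the centred disc of area $\int_Bh^2$. Testing a positive tensor with such a map is the device of \cite{Se}.

\begin{lem}\label{lem:det}
Let $\Omega\subset\R^2$ be bounded and open. Let $A$ be a continuous field of symmetric positive definite matrices on $\overline\Omega$, and let $\Phi=(\phi_1,\phi_2)\in C^1(\overline\Omega,\R^2)$. Assume that there are $M_1,M_2\ge0$ such that
\begin{equation}
\int_\Omega\sum_{i,l=1}^2\partial_{il}\psi(\Phi)\,\langle A\nabla\phi_i,\nabla\phi_l\rangle\,dx\le M_1\sup|\partial_1\psi|+M_2\sup|\partial_2\psi|\label{hyp}
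\end{equation}
whenever $\psi$ is smooth, convex and Lipschitz on an open convex set containing $\Phi(\overline\Omega)$ and $0$. Then
\[
\int_\Omega|A\nabla\phi_1\wedge A\nabla\phi_2|\,dx\le\frac{M_1M_2}{\pi}.
\]
\end{lem}

\begin{proof}
We may suppose that $M_i>0$ and then, dividing $\phi_i$ by $M_i$, that $M_1=M_2=1$. Let $B$ be an open disc containing $\Phi(\overline\Omega)$ and $0$, and set
\[
W(z):=\sum_{x\in\Omega,\ \Phi(x)=z}\sqrt{\det A(x)} .
\]
By the area formula, $W\in L^1(B)$. The integrand in \eqref{hyp} is $\tr(D^2\psi(\Phi)\,T)$ with $T=D\Phi\,A\,D\Phi^{\mathsf T}\ge0$, so it is at least $2\sqrt{\det D^2\psi(\Phi)\det T}$. With $\psi$ as in \eqref{MA} we get
\[
\int_BhW\,dz=\int_\Omega h(\Phi)\sqrt{\det A}\,|\det D\Phi|\,dx\le\pi^{-1/2}\|h\|_{L^2(B)} .
\]
By approximation, this holds for all bounded measurable $h\ge0$. Taking $h=\min\{W,L\}$ and letting $L\to\infty$, we find $\int_BW^2\le1/\pi$. Since $A\nabla\phi_1\wedge A\nabla\phi_2=\det A\,\det D\Phi$, the area formula now gives
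\[
\int_\Omega|A\nabla\phi_1\wedge A\nabla\phi_2|\,dx=\int_B\sum_{\Phi(x)=z}\det A(x)\,dz\le\int_BW^2dz\le\frac1\pi.\qedhere
\]
\end{proof}

\subsection{A covering lemma}

For a cube $Q\subset\R^n$ of side $\ell=\ell(Q)$, let $2Q$ be the concentric closed cube of side $2\ell$. Given $f$ and $\mu>0$, we call $Q$ \emph{$\mu$-good} if
\begin{equation}
\ell^2\sup_{2Q}|\nabla f|\le2\mu+\ell\inf_{2Q}|f| .\label{good}
\end{equation}

\begin{lem}\label{lem:cover}
Let $f\in C^\infty(2Q_0)$ and $\mu_0,\delta>0$. For every $\mu\in(0,\mu_0]$, the cube $Q_0$ can be partitioned into $\mu$-good cubes $Q$ such that
\[
\ell(Q)\ge c\sqrt\mu\qquad\text{and}\qquad\sum_Q\ell(Q)^{n-1}\le C\mu^{-\delta},
\]
with $c$ and $C$ independent of $\mu$.
\end{lem}

\begin{proof}
Fix an integer $k>1/\delta$. Divide $Q_0$ into equal cubes $Q'$ of side $R$ comparable to $\mu^{1/(k+1)}$. We take the constant of proportionality so small that the Taylor polynomial $P$ of $f$ of degree $k-1$ at the centre of $Q'$ satisfies
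\[
R|f-P|+R^2|\nabla(f-P)|\le\mu\qquad\text{on }2Q'.
\]
Subdivide each $Q'$ dyadically, stopping at good cubes. A bad cube satisfies $\ell^2\sup|\nabla f|>2\mu$. Hence there are at most $C\log(2\mu_0/\mu)$ generations, and all sides are at least $c\sqrt\mu$.

Let $Q\subset Q'$ be a bad cube of side $\ell$. Then $\ell\sup_{2Q}|\nabla P|>\inf_{2Q}|P|$. By the equivalence of norms on polynomials of degree less than $k$, we have $\sup_Q|P|<C\ell\sup_Q|\nabla P|$. For the same reason, $|\nabla P|\ge\frac12\sup_Q|\nabla P|$ on a subset of $Q$ of measure at least $c\ell^n$. This subset lies in
\[
\bigcup_{i=1}^n\{x\in Q':|P|<C\ell|\partial_iP|\}.
\]
On a line parallel to the $i$-th axis on which $P\not\equiv0$, we have $|\partial_iP/P|\le\sum_j|x_i-z_j|^{-1}$, where the $z_j$ are the complex roots. So the $i$-th set meets every line parallel to that axis in length at most $C\ell$, and the union has measure at most $C\ell R^{n-1}$.

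It follows that $Q'$ contains at most $C(R/\ell)^{n-1}$ bad cubes of side $\ell$. Every selected cube is one of the $Q'$ or a child of a bad cube. Therefore
\[
\sum_Q\ell(Q)^{n-1}\le CR^{-n}R^{n-1}\log(2\mu_0/\mu)\le C\mu^{-\delta}.\qedhere
\]
\end{proof}

\section{The planar case $n=2$}\label{sec:plane}

We begin with a priori estimates. Let $\Omega$ be a convex domain of diameter $d$ containing the origin, and let $f\in C_c^\infty(\Omega)$. Let $u\in C^\infty(\overline\Omega)$ solve \eqref{reg} with $\partial_\nu u=0$ on $\partial\Omega$. We write
\[
V=V(f),\qquad m=|\sigma|,\qquad A=D^2\HH^*_\eps(\nabla u),
\]
and $\omega=\sigma/m$ where $m>0$. With the infinitesimal rigid motions $X_1=(1,0)$, $X_2=(0,1)$ and $X_3=x^\perp$ we associate
\[
\phi_i:=\langle X_i,\nabla u\rangle,\qquad j_i:=A\nabla\phi_i,\qquad\Phi:=(\phi_1,\phi_2,\phi_3).
\]
We have $\nabla\phi_3=-x_2\nabla\phi_1+x_1\nabla\phi_2-(\nabla u)^\perp$ and $A(\nabla u)^\perp=\sigma^\perp$. Hence
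\begin{equation}
j_1=\partial_1\sigma,\qquad j_2=\partial_2\sigma,\qquad\sigma^\perp=-x_2j_1+x_1j_2-j_3 .\label{currents}
\end{equation}
From \eqref{currents} and $\dv\sigma=-f$ one checks that, for $i=1,2,3$,
\begin{equation}
j_i=\big(\nabla(X_i\wedge\sigma)\big)^\perp-fX_i,\qquad\text{and so}\qquad\dv j_i=-\langle X_i,\nabla f\rangle .\label{divj}
\end{equation}
Moreover $\frac12\partial_im^2=j_i\wedge\sigma^\perp$ for $i=1,2$, that is,
\begin{equation}
\tfrac12\,\partial_im^2=x_i\,j_1\wedge j_2-j_i\wedge j_3 .\label{key}
\end{equation}

To apply Lemma \ref{lem:det} we must handle the boundary, where we have no $L^1$ bound for $\langle j_i,\nu\rangle$. The convexity of $\Omega$ and of the test function will take its place. In the next two lemmas $\partial\Omega$ is smooth and has curvature $\kappa>0$. Let $s$ be the counterclockwise arc length and $\tau=\nu^\perp$, so that $\tau'=-\kappa\nu$ and $\nu'=\kappa\tau$. Define $P,N:\partial\Omega\to\R^3$ by $P_i=\langle X_i,\tau\rangle$ and $N_i=\langle X_i,\nu\rangle$. Then
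\begin{equation}
P'=-\kappa N,\qquad N'=\kappa P-(0,0,1).\label{frenet}
\end{equation}
On $\partial\Omega$ we have $\nabla u=t\tau$ for a smooth function $t=t(s)$. Consequently $\sigma=G(t)\tau$, $m=|G(t)|$ and $\Phi=tP$.

\begin{lem}\label{lem:bdry}
Let $\psi$ be smooth, convex and Lipschitz on an open convex subset of $\R^3$ containing $\Phi(\overline\Omega)$ and $0$. Consider the nonnegative quantities
\begin{align*}
I(\psi)&:=\int_\Omega\sum_{i,l=1}^3\partial_{il}\psi(\Phi)\langle A\nabla\phi_i,\nabla\phi_l\rangle\,dx,\\
J(\psi)&:=\int_{\partial\Omega}\kappa\int_0^{t}G'(r)\,r\,\langle D^2\psi(rP)N,N\rangle\,dr\,ds .
\end{align*}
Then
\begin{equation}
I(\psi)+J(\psi)\le\int_\Omega\sum_{i=1}^3\partial_i\psi(\Phi)\langle X_i,\nabla f\rangle\,dx+2\sup|\partial_3\psi|\int_{\partial\Omega}m\,ds .\label{bdry}
\end{equation}
\end{lem}

\begin{proof}
On $\partial\Omega$ we have $f=0$ and $X_i\wedge\sigma=G(t)N_i$. So \eqref{divj} gives $\langle j_i,\nu\rangle=-\frac{d}{ds}(G(t)N_i)$. Integrating by parts, we see that $I(\psi)$ equals the first integral on the right of \eqref{bdry} plus
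\[
\mathcal B:=-\int_{\partial\Omega}\Big\langle\frac{d}{ds}\big(G(t)N\big),\nabla\psi(tP)\Big\rangle\,ds .
\]
Consider the periodic function $Z(s)=\int_0^{t}G'(r)\langle N,\nabla\psi(rP)\rangle\,dr$. By \eqref{frenet},
\[
Z'=\frac{dG(t)}{ds}\langle N,\nabla\psi(tP)\rangle+\int_0^tG'(r)\Big[\langle N',\nabla\psi(rP)\rangle-\kappa r\langle D^2\psi(rP)N,N\rangle\Big]dr .
\]
Adding $\int_{\partial\Omega}Z'\,ds=0$ to $\mathcal B$ removes the derivative of $t$:
\[
\mathcal B+J(\psi)=\int_{\partial\Omega}\int_0^tG'(r)\,\big\langle\kappa P-(0,0,1),\,\nabla\psi(rP)-\nabla\psi(tP)\big\rangle\,dr\,ds .
\]
The function $r\mapsto\langle P,\nabla\psi(rP)\rangle$ is nondecreasing. Hence the contribution of $\kappa P$ is nonpositive for either sign of $t$. The remaining contribution is at most $2\sup|\partial_3\psi|\int_{\partial\Omega}|G(t)|\,ds$.
\end{proof}

\begin{lem}\label{lem:apriori}
We have
\begin{equation}
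\int_{\partial\Omega}m\,ds\le dV,\qquad\int_{\{m>0\}}m|D\omega|^2dx\le pV,\qquad\int_\Omega|\nabla m^2|\,dx\le6dV^2 .\label{apriori}
\end{equation}
\end{lem}

\begin{proof}
Let $\psi$ be a convex $L$-Lipschitz function of $\xi=(z_1,z_2)$ alone, smooth for $\xi\ne0$. Apply \eqref{bdry} to its mollifications and use Fatou's lemma. We obtain
\begin{equation}
I(\psi)+J(\psi)\le LV,\label{transl}
\end{equation}
where the integral $I(\psi)$ is now taken over $\{m>0\}$. Recall that the first two components of $P$ and $N$ are those of $\tau$ and $\nu$.

Let $h$ be the support function of $\Omega$, and take $\psi(\xi)=h(\xi^\perp)+h(-\xi^\perp)$. Then $L\le d$. Differentiating the identity $\nabla h(\nu(s))=x(s)$ gives $\langle D^2h(\nu)\tau,\tau\rangle=1/\kappa$. So for $r\neq0$,
\[
|r|\,\langle D^2\psi(r\tau)\nu,\nu\rangle=\langle D^2h(\nu)\tau,\tau\rangle+\langle D^2h(-\nu)\tau,\tau\rangle\ge\frac1\kappa .
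\]
Thus $J(\psi)\ge\int_{\partial\Omega}m$, which proves the first estimate.

Next take $\psi(\xi)=|\xi|$. The integrand of $I(\psi)$ is then $|\nabla u|\tr(D\omega\,A\,D\omega^{\mathsf T})$. The eigenvalues of $|\nabla u|A$ are $m$ and $m/e(m)$, and both are at least $m/p$ by \eqref{elast}. The second estimate follows from \eqref{transl}.

Finally, apply \eqref{bdry} to functions $\psi$ of two of the three variables. By the first estimate and $|X_3|\le d$, each pair $(\phi_i,\phi_l)$ satisfies \eqref{hyp} with the corresponding two of the constants
\[
M_1=M_2=V,\qquad M_3=3dV .
\]
Lemma \ref{lem:det} and \eqref{key} give $\int_\Omega|\partial_im^2|\le\frac8\pi dV^2\le3dV^2$ for $i=1,2$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:main}]
We may assume that $0\in\Omega$. Take regularized flows $\sigma_k$ in smooth convex domains $\Omega_k$ with positive curvature, and let $m_k=|\sigma_k|$. They satisfy \eqref{apriori} with $V=V(f)$ and $d=\diam\Omega_k\to\diam\Omega$.

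The convex sets $\Omega_k$ lie between two fixed discs, so the Sobolev--Poincar\'e and trace inequalities hold on them with constants depending only on $\Omega$. If $c_k^2$ is the mean of $m_k^2$ over $\Omega_k$, we get
\[
\|m_k^2-c_k^2\|_{L^2(\Omega_k)}+\|m_k^2-c_k^2\|_{L^1(\partial\Omega_k)}\le CV^2 .
\]
Integrate the inequality $c_k\le m_k+|m_k^2-c_k^2|^{1/2}$ over $\partial\Omega_k$ and use the first estimate in \eqref{apriori}. This gives $c_k\le CV$, and hence $\|m_k\|_{L^4(\Omega_k)}\le CV$.

The field $m_k\sigma_k$ is of class $C^1$, and its derivative vanishes where $m_k=0$. Elsewhere it equals $m_k^2\omega_k$. Therefore
\[
\int_{\Omega_k}|D(m_k\sigma_k)|\le\int_{\Omega_k}|\nabla m_k^2|+\Big(\int_{\{m_k>0\}}m_k|D\omega_k|^2\Big)^{1/2}\Big(\int_{\Omega_k}m_k^3\Big)^{1/2}\le C\sqrt p\,V^2 .
\]
By compactness and Lemma \ref{lem:conv}, a subsequence of $\sigma_k$ converges to $\sigma_0$ in $L^2(\Omega)$. The lower semicontinuity of the total variation yields \eqref{main1} and the bound on the first term of \eqref{main2}.

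Extension by zero is bounded from $BV(\Omega)$ to $BV(\R^2)$. So the bound on the second term follows from the elementary inequality $|\xi-\eta|^2\le2\big||\xi|\xi-|\eta|\eta\big|$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:stab}]
If $\lambda=0$, we may replace $\Omega$ by a square of comparable diameter that contains it. So let $\Omega$ be a rectangle centred at the origin, with sides parallel to the axes. We first work with the regularized problem, in the notation of the beginning of this section. We claim that the quantities
\[
M_i:=\int_\Omega|\dv j_i|\,dx+\int_{\partial\Omega}|\langle j_i,\nu\rangle|\,ds
\]
satisfy
\begin{equation}
M_1,M_2\le2V,\qquad M_3\le CdV.\label{rect}
\end{equation}

Write $\sigma=(\sigma^1,\sigma^2)$ and let $\Gamma$ be the union of the horizontal sides. On $\Gamma$ we have $\phi_2=0$. On the vertical sides, $\langle j_2,\nu\rangle=\pm\partial_2\sigma^1=0$. Given a smooth $\zeta:\Gamma\to[-1,1]$, let $z\in W^{1,2}(\Omega)$ minimize $\int_\Omega\langle A\nabla z,\nabla z\rangle$ subject to $z=\zeta$ on $\Gamma$. Then $|z|\le1$, and $\int_\Omega\langle j_2,\nabla z\rangle=0$ because $\phi_2$ is an admissible variation. Hence
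\[
\int_\Gamma\zeta\,\langle j_2,\nu\rangle\,ds=\int_\Omega z\dv j_2\,dx\le V .
\]
This proves $M_2\le2V$, and the proof for $M_1$ is the same.

On $\Gamma$ we have $m=|\sigma^1|$ and $|\partial_1\sigma^1|=|\langle j_2,\nu\rangle|$, and $\sigma$ vanishes at the corners. Thus $m\le V$ on $\Gamma$, and likewise on the vertical sides. The bound on $M_3$ now follows from \eqref{currents} and \eqref{divj}. This proves \eqref{rect}.

An integration by parts shows that each pair $(\phi_i,\phi_l)$ satisfies \eqref{hyp} with the constants $M_i,M_l$. By Lemma \ref{lem:det} and \eqref{key},
\begin{equation}
\int_\Omega|\nabla m^2|\,dx\le CdV^2 .\label{rectBV}
\end{equation}

Now let $f_0,f_1\in C_c^\infty(\Omega)$. For $\theta\in[0,1]$, let $u_\theta$ be the Neumann solution with zero mean for the datum $f_\theta=(1-\theta)f_0+\theta f_1$. It depends smoothly on $\theta$, by the implicit function theorem in H\"older spaces applied to the reflected periodic problem. Denoting $\partial_\theta$ by a dot, we have
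\[
\dot\sigma=A\nabla\dot u,\qquad-\dv\dot\sigma=f_1-f_0,\qquad\langle\dot\sigma,\nu\rangle=0\ \text{ on }\partial\Omega .
\]
So the pair $(\dot u,\phi_i)$ satisfies \eqref{hyp} with the constants $\|f_1-f_0\|_{L^1}$ and $M_i$. By \eqref{currents},
\[
\tfrac12\,\partial_\theta m^2=\dot\sigma\wedge\sigma^\perp=-x_2\,\dot\sigma\wedge j_1+x_1\,\dot\sigma\wedge j_2-\dot\sigma\wedge j_3 .
\]
Lemma \ref{lem:det} and \eqref{rect} give
\[
\int_\Omega|\partial_\theta m^2|\,dx\le Cd\,V(f_\theta)\,\|f_1-f_0\|_{L^1}.
\]
Integration in $\theta$ proves the theorem for the regularized problem.

For $f_0,f_1\in BV(\Omega)$, apply this to the regularized flows of the two data, taken in the same rectangles $\Omega_k$ and with the same $\eps_k$. By \eqref{rectBV}, the $L^1$ bound in \eqref{minseq} and Poincar\'e's inequality, their squared moduli are bounded in $W^{1,1}(\Omega)$. Lemma \ref{lem:conv} then allows us to pass to the limit.
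\end{proof}

\begin{proof}[\bfseries Proof of Corollary \ref{cor:besov}]
Let $f_k=f*\varrho_k$, and let $\Omega$ be an open square containing the supports of $f$ and of all $f_k$. Let $\sigma_k$ be the minimizer of \eqref{P1} for $f_k$, with $\lambda=0$, and let $m_k=|\sigma_k|$. Comparison with $\sigma_0*\varrho_k$ gives \eqref{minseq}. The assumption on $f$ implies
\[
V(f_k)\le C2^{k(1-\alpha)},\qquad\|f_{k+1}-f_k\|_{L^1}\le C2^{-k\alpha}.
\]
By Theorem \ref{thm:stab}, $\|m_{k+1}^2-m_k^2\|_{L^1}\le C2^{-k(2\alpha-1)}$. Summing and using Lemma \ref{lem:conv}, we find $\|m^2-m_k^2\|_{L^1}\le C2^{-k(2\alpha-1)}$. Since $m_k$ has compact support in $\Omega$, Theorem \ref{thm:main} now gives
\[
\|\Delta_hm\|_{L^2}^2\le\|\Delta_h(m^2)\|_{L^1}\le C2^{-k(2\alpha-1)}+C|h|\,2^{2k(1-\alpha)} .
\]
For $|h|\le1$ we choose $2^{-k}$ comparable to $|h|$, and obtain the bound $C|h|^{2\alpha-1}$.
\end{proof}

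\section{The singular case $1<q<2$}\label{sec:sing}

In this section $n\ge2$, $\lambda=1$ and $p>2$.

\begin{proof}[\bfseries Proof of Theorem \ref{thm:loc}]
\emph{Step 1: approximation.} Fix a ball $B\Subset\Omega$ and a cube $Q_0$ with $2Q_0\subset B$. Let $u_\eps\in u+W_0^{1,q}(B)$ solve \eqref{reg}, and let $\sigma_\eps$ be its flux. Since $\dv(\sigma-\sigma_\eps)=0$, convexity gives
\[
\int_B\big(\HH_\eps(\sigma)-\HH_\eps(\sigma_\eps)\big)\ge\int_B\langle\nabla u_\eps,\sigma-\sigma_\eps\rangle=\int_B\langle\nabla u,\sigma-\sigma_\eps\rangle .
\]
On the other hand, $\nabla u\in\partial\HH(\sigma)$ and $p>2$, so
\[
\HH_\eps(\sigma_\eps)\ge\HH(\sigma_\eps)\ge\HH(\sigma)+\langle\nabla u,\sigma_\eps-\sigma\rangle+c|\sigma_\eps-\sigma|^p .
\]
Hence $c\int_B|\sigma_\eps-\sigma|^p\le\int_B(\HH_\eps(\sigma)-\HH(\sigma))\to0$. It therefore suffices to prove estimates in $Q_0$ that are uniform in $\eps$. From now on we omit the index $\eps$.

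\medskip
\emph{Step 2: an identity.} Let $m=|\sigma|$. On the open set $\{m>0\}$ put
\[
\omega=\sigma/m,\qquad\Pi=\mathrm{Id}-\omega\otimes\omega,\qquad b=(D\omega)\omega,\qquad S=(D\omega)\Pi,\qquad K=\dv\omega .
\]
We have $D\omega=\Pi D^2u/|\nabla u|=S+b\otimes\omega$. Thus $b\perp\omega$, the matrix $S$ is symmetric, $S\omega=0$ and $K=\tr S$. It follows that
\[
K^2\le(n-1)|S|^2,\qquad\dv(b-K\omega)=\tr\big((D\omega)^2\big)-K^2=|S|^2-K^2 .
\]
Let $e=e(m)$ be as in \eqref{elast}. From $b=\Pi\nabla\log g(m)$ and $\dv(m\omega)=-f$ we get
\begin{equation}
\Pi\nabla m=\frac me\,b,\qquad\langle\omega,\nabla m\rangle=-f-mK .\label{gradm}
\end{equation}
For a piecewise $C^1$ function $\varphi=\varphi(m)$, define $Y=\varphi\,(b-K\omega)-f\omega$. The above formulas give, almost everywhere in $\{m>0\}$,
\begin{equation}
\dv Y=m\varphi'\,\frac{|b|^2}{e}+\varphi|S|^2-(\varphi-m\varphi')K^2+(\varphi'-1)fK-\langle\omega,\nabla f\rangle .\label{ident}
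\end{equation}
Moreover,
\begin{equation}
Y=(e\Pi+\omega\otimes\omega)\nabla m\qquad\text{wherever }\varphi(m)=m .\label{Ylin}
\end{equation}

Since $mg'(m)\ge m^{p-1}$ and $g(m)\le C(1+m)^{p-1}$, we have $c\min\{1,m^{p-1}\}\le e\le p$. Take $\varphi(m)=m$ in \eqref{ident} and \eqref{Ylin}. We see that $(m-1)_+$ is a subsolution of a uniformly elliptic equation in divergence form with bounded right-hand side. The local maximum principle \cite[Theorem 8.17]{GT} and Step 1 give $m\le\mu_0$ in $2Q_0$, with $\mu_0$ independent of $\eps$. Setting $E:=|b|^2/e+|S|^2$, we deduce from \eqref{gradm} that
\begin{equation}
|D\sigma|^2\le C\,m^{1-p}\,(f^2+m^2E)\qquad\text{in }2Q_0\cap\{m>0\}.\label{Dsigma}
\end{equation}

\medskip
\emph{Step 3: one level in one cube.} Fix $a$ with $\frac{n-2}{n-1}<a<1$. Let $0<\mu\le\mu_0$ and $L_\mu=\{\mu<m\le2\mu\}$, and let $Q\subset Q_0$ be a $\mu$-good cube of side $\ell$. Put $\Lambda=2\mu+\ell\inf_{2Q}|f|$. Then $\Lambda\le C$, and \eqref{good} gives
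\[
\ell|f|+\ell^2|\nabla f|\le C\Lambda\qquad\text{in }2Q .
\]
We use \eqref{ident} with $\varphi(m)=\min\{m,\Lambda^{1-a}m^a\}$. Where $m\le\Lambda$, the third and fourth terms vanish. Where $m>\Lambda$, we have $m\varphi'=a\varphi$, $0<\varphi'<1$ and $\varphi\ge\Lambda$. There
\[
\varphi|S|^2-(\varphi-m\varphi')K^2\ge\big(1-(1-a)(n-1)\big)\varphi|S|^2,
\]
and the coefficient is positive by the choice of $a$. By Young's inequality, the term $|fK|$ can be absorbed at the cost of $Cf^2/\Lambda$. So in $2Q\cap\{m>0\}$,
\[
\dv Y\ge c\,\varphi E-C\Lambda\ell^{-2},\qquad|Y|\le C\varphi\sqrt E+C\Lambda\ell^{-1},\qquad\varphi+\Lambda\le C\Lambda^{1-a}.
\]

Let $\chi$ be equal to $0$ on $[0,\mu/2]$, equal to $1$ on $[2\mu,\infty)$, and affine in between. Let $\eta$ be a cut-off function supported in $2Q$, with $\eta=1$ on $Q$ and $|\nabla\eta|\le C/\ell$. Multiply the first inequality by $\chi(m)\eta^2$, integrate by parts and apply Young's inequality. We obtain
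\[
\int\chi(m)\,\eta^2\varphi E\,dx+\int\chi'(m)\,\eta^2\langle Y,\nabla m\rangle\,dx\le C\ell^{n-2}\Lambda^{1-a}.
\]
Where $0<m\le2\mu$ we have $\varphi=m$, so $\langle Y,\nabla m\rangle\ge(f+mK)^2$ by \eqref{gradm} and \eqref{Ylin}. It follows that
\begin{equation}
\int_{Q\cap L_\mu}(f^2+\mu^2E)\,dx\le C\ell^{n-2}\mu\,\Lambda^{1-a}.\label{level}
\end{equation}
By \eqref{Dsigma}, this implies
\begin{equation}
\int_{Q\cap L_\mu}|D\sigma|^2dx\le C\ell^{n-2}\mu^{2-p}\Lambda^{1-a}.\label{L2cube}
\end{equation}

Estimate \eqref{level} also bounds the measure of $Q\cap L_\mu$. Indeed, $\Lambda^2\le2\ell^2f^2+8\mu^2$ in $Q$ and $\mu\le C\Lambda^{1-a}$, so $|Q\cap L_\mu|\le C\ell^n\mu\Lambda^{-1-a}$. Taking a geometric mean with the trivial bound $\ell^n$, we get
\[
|Q\cap L_\mu|\le C\ell^n\mu^{\frac{1-a}{1+a}}\Lambda^{a-1}.
\]
We combine this with \eqref{L2cube} by the Cauchy--Schwarz inequality. The powers of $\Lambda$ cancel, and
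\begin{equation}
\int_{Q\cap L_\mu}|D\sigma|\,dx\le C\ell^{n-1}\mu^{\frac1{1+a}-\frac{p-1}2}.\label{L1cube}
\end{equation}

\medskip
\emph{Step 4: conclusion.} The exponent in \eqref{L1cube} tends to $\gamma$ as $a\downarrow\frac{n-2}{n-1}$. We sum \eqref{L1cube} and \eqref{L2cube} over the partition given by Lemma \ref{lem:cover}, with $\delta$ small. For every $\beta<\gamma$ we find
\[
\int_{Q_0\cap L_\mu}|D\sigma|\,dx\le C\mu^{\beta},\qquad\int_{Q_0\cap L_\mu}|D\sigma|^2dx\le C\mu^{1-p}.
\]

If $\gamma>0$, take $\beta=\gamma/2$. For $1<r<2$, H\"older's inequality gives
\[
\int_{Q_0\cap L_\mu}|D\sigma|^rdx\le C\mu^{\beta(2-r)-(p-1)(r-1)},
\]
and the exponent is positive if $r$ is close to $1$. We sum over $\mu=2^{-i}\mu_0$. Since $D\sigma=0$ almost everywhere in $\{m=0\}$, this bounds $\sigma$ in $W^{1,r}(Q_0)$ and proves $(a)$.

If $\gamma\le0$, then $\beta<0$. The truncated field $\sigma^\mu=(m-\mu)_+\omega$ satisfies $|\sigma-\sigma^\mu|\le\mu$ and $|D\sigma^\mu|\le|D\sigma|\mathbf 1_{\{m>\mu\}}$. Summing over the levels $2^i\mu$, we get $\int_{Q_0}|D\sigma^\mu|\le C\mu^\beta$. Hence, for $Q_1\Subset Q_0$ and small $h$,
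\[
\|\Delta_h\sigma\|_{L^1(Q_1)}\le C\mu+C|h|\mu^\beta .
\]
The choice $\mu=|h|^{1/(1-\beta)}$ proves $(b)$.
\end{proof}

\section{Counterexamples}\label{sec:cex}

To prove Theorem \ref{thm:cex}, we force the traffic into infinitely many thin lanes separated by empty strips. A lane of width $w$ carries a mean intensity of order at least $w^{2(q-1)}$.

\begin{proof}[\bfseries Proof of Theorem \ref{thm:cex}]
It suffices to treat $n=2$, since one can add variables on which $u$ does not depend. For $j\ge2$ let $w_j=c_0/(j\log^2j)$, where $c_0$ is chosen so that $\sum3w_j=\frac12$. Place consecutive intervals $J_j$ of length $3w_j$ in $[\frac14,\frac34]$, and let $I_j$ be the open middle third of $J_j$. Set
\[
Z=[0,1]\setminus\bigcup_jI_j,\qquad h(y)=\tfrac15\dist(y,Z)^2,\qquad\Omega=(-1,1)\times(0,1).
\]
Let $u$ minimize $\int_\Omega(|\nabla u|-1)_+^q$ in $W^{1,q}(\Omega)$ subject to $u(\pm1,y)=\pm(1+h(y))$. Let $\sigma=(\sigma^1,\sigma^2)$ be its flux and $m=|\sigma|$. Then
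\begin{equation}
\int_\Omega\langle\sigma,\nabla\zeta\rangle\,dx=0\quad\text{for all }\zeta\in W^{1,q}(\Omega)\text{ vanishing on the vertical sides.}\label{EL}
\end{equation}
We shall use the pointwise inequality
\begin{equation}
\langle\sigma,\nabla u-\xi\rangle\ge(|\nabla u|-1)_+^q\qquad\text{for }|\xi|\le1.\label{mono}
\end{equation}

\emph{The empty strips.} Define the $1$-Lipschitz functions
\[
v^+(x)=\max_{0\le y\le1}\big\{1+h(y)-|x-(1,y)|\big\},\qquad v^-(x)=-v^+(-x_1,x_2).
\]
Taking $y=x_2$ shows that $v^+\ge x_1+h(x_2)$. Hence $v^-\le u\le v^+$ on the vertical sides. Testing \eqref{EL} with $(u-v^+)_+$ and $(v^--u)_+$, and using \eqref{mono}, we find that $\sigma=0$ almost everywhere in $\{u>v^+\}\cup\{u<v^-\}$.

If $x_2\in Z$, then for every $y\in[0,1]$,
\[
|x-(1,y)|\ge1-x_1+\tfrac15(y-x_2)^2\ge1-x_1+h(y).
\]
So $v^+(x)=v^-(x)=x_1$. Since $\sigma$ also vanishes almost everywhere in $\{u=x_1\}$, we conclude that $\sigma=0$ almost everywhere in $(-1,1)\times Z$.

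\emph{The lanes.} Fix $j$, and write $w=w_j$ and $D=(-1,1)\times I_j$. On $I_j$ we have $h\le w^2/20$ and $|h'|\le w/5$. Therefore $v=x_1(1+h(x_2)-w^2)$ satisfies $|\nabla v|\le1$ in $D$. Let $\eta$ be a cut-off function supported in $J_j$ and equal to $1$ on $I_j$. We test \eqref{EL} with $\eta(x_2)(u-v-w^2x_1)$. By \eqref{mono} and Jensen's inequality on horizontal lines,
\[
w^2\int_D\sigma^1\,dx=\int_D\langle\sigma,\nabla u-\nabla v\rangle\,dx\ge\int_D(\partial_1u-1)_+^q\,dx\ge2\int_{I_j}h^q\,dy\ge c\,w^{2q+1}.
\]
Test functions of the form $\zeta(x_1)\eta(x_2)$ show that $\int_{I_j}\sigma^1dx_2$ does not depend on $x_1$. So, with $D_j=(-\frac12,\frac12)\times I_j$, Jensen's inequality gives
\[
\int_{D_j}m^\beta dx\ge c\,w_j^{1+2\beta(q-1)},\qquad\beta=1,2.
\]

\emph{Conclusion.} Let $N$ be large and $t=w_N$. For $\frac34N\le j\le N$ we have $t\le w_j\le2t$. Starting from a point of $D_j$, one or two steps of size $t$ upwards lead into the adjacent empty strip. Hence $\int_{D_j}m^\beta\le2\int_{D_j}|\Delta_{(0,t)}m^\beta|$. Summing over these $j$, we obtain
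\[
\int_{(-\frac12,\frac12)\times(\frac14,\frac34)}|\Delta_{(0,t)}m^\beta|\,dx\ge cN\,t^{1+2\beta(q-1)}\ge\frac{c\,t^{2\beta(q-1)}}{\log^2(1/t)} .
\]
The case $\beta=1$ gives the first assertion, and the case $\beta=2$ gives the last one.
\end{proof}

We finish with the sharpness of our results on the transport density.

\begin{prop}\label{prop:sharp}
Let $n=2$ and $\lambda=0$. All data below have compact support and zero mean, and $m$ denotes their transport density.

\noindent $(a)$ For $\frac12<\alpha<1$ there is $f\in B^\alpha_{1,\infty}$, and for $\alpha=1$ there is $f\in BV$, such that $m\notin B^s_{2,\infty}$ for every $s>\alpha-\frac12$. There is also $f\in B^{1/2}_{1,\infty}$ with $m\notin L^2$.

\noindent $(b)$ There is $f\in BV$ with $m\notin BV$.
\end{prop}

\begin{proof}
A compactly supported field $\sigma$ is optimal for the datum $f=-\dv\sigma$ if $\langle\sigma,\nabla u\rangle=|\sigma|$ for some $1$-Lipschitz function $u$. We say that such a $u$ calibrates $\sigma$.

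$(a)$ Let $0\le F\in C_c^\infty(\R)$ with $F\not\equiv0$. For $\frac12\le\alpha\le1$ set
\[
m=F(x_1)\,x_2^{\alpha-1}\mathbf 1_{(0,1)}(x_2).
\]
The field $\sigma=(m,0)$ is calibrated by $x_1$, and $f=-\partial_1m$ has the required regularity. If $\alpha>\frac12$, then $\|\Delta_{(0,t)}m\|_{L^2}^2\ge c\,t^{2\alpha-1}$ for small $t>0$. If $\alpha=\frac12$, then $m\notin L^2$.

$(b)$ Let $N\ge10$ be an integer, and let $\mathcal K$ be the convex body with support function
\[
\theta\mapsto\frac2N-\frac{\cos N\theta}{N(N^2-1)} .
\]
Its radius of curvature is $(2+\cos N\theta)/N$. Outside $\mathcal K$ we use as coordinates $s=\frac2N+\dist(x,\mathcal K)$ and the angle $\theta$ of $\nabla s$. In these coordinates the Euclidean metric is $ds^2+J^2d\theta^2$, with $J=s+\frac1N\cos N\theta$.

Fix a smooth convex $F$ with $F(t)=0$ for $t\le3$ and $F(t)=t-4$ for $t\ge5$. Fix also a smooth $\chi\ge0$ with $\chi(s)=1$ for $s\le1$ and $\chi(s)=0$ for $s\ge2$. Put
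\[
M=NF'(Ns)J-F(Ns),\qquad\sigma=\chi(s)\frac MJ\,\nabla s,
\]
and $\sigma=0$ in $\mathcal K$. Since $\partial_sM=N^2F''(Ns)J$, we have $M\ge0$. So $\sigma$ is calibrated by $\min\{s-2,0\}$, which is supported in the disc of radius $3$. For $s\ge5/N$ we have
\[
M=4+\cos N\theta,\qquad\frac MJ=N-\frac{Ns-4}{J}.
\]
Thus $\dv\sigma=N^2F''(Ns)+\chi'(s)M/J$, and $V(\dv\sigma)\le CN$. On the other hand,
\[
\int\big|\nabla|\sigma|\big|\,dx\ge\int_{5/N}^1\int_0^{2\pi}\frac{(Ns-4)\,|\sin N\theta|}{J^2}\,d\theta\,ds\ge c\,N\log N .
\]

Call this field $\sigma^{(N)}$. Choose disjoint discs $B_{3\ell_i}(y_i)$ in a bounded set, and integers $N_i\ge10$ with $\ell_i\log N_i\ge2^i$. The field
\[
\sum_i\frac{2^{-i}}{N_i}\,\sigma^{(N_i)}\Big(\frac{x-y_i}{\ell_i}\Big)
\]
is calibrated by the sum of the rescaled calibrations. The total variation of its divergence is at most $C\sum2^{-i}$. That of its modulus is at least $c\sum2^{-i}\ell_i\log N_i=\infty$.
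\end{proof}

\begin{rem}\label{rem:Dw}
Statement $(b)$ was first asserted by Dweik \cite{Dw1}. We have given an independent proof because the construction in the arXiv version of \cite{Dw1} appears to conflict with Theorem \ref{thm:main}. As we read it, the explanation is a sign condition. There a family of segments is prescribed, and the datum is adjusted so that mass is balanced on each of them. On the limiting segment $0<t<1$, the datum is a multiple of $6t^2-6t+1$ and the Jacobian of the family is proportional to $t$. The resulting flux is a multiple of
\[
\frac1t\int_0^ts\,(6s^2-6s+1)\,ds=\tfrac12\,t(1-t)(1-3t).
\]
This changes sign, so the prescribed segments cannot be the transport rays.
\end{rem}

\end{document}
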